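\documentclass[12pt,british]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{babel}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\x}{\mathbf x}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Embeddings of finite-index subgroups of surface braid groups are induced by coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ and $N$ be closed, orientable surfaces of genus $g\geq 3$ and $h\geq 2$ respectively, and let $n\geq 2$ and $m\geq 1$. We show that every embedding of a finite-index subgroup of the braid group $B_n(M)$ in $B_m(N)$ is obtained by lifting braids along a covering $N\to M$, and then possibly erasing some strings. The same holds for every homomorphism that is non-trivial on a power of a Dehn twist about the boundary of a disc. Consequently, $B_n(M)$ virtually embeds in a braid group of a compact, connected surface if and only if that surface covers $M$.
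\end{abstract}

\section{Introduction}

For a connected surface $M$, let $F_n(M)$ be the space of ordered $n$-tuples of distinct points of $M$. Its fundamental group is the \emph{pure braid group} $P_n(M)$, and that of its quotient by the symmetric group is the \emph{braid group} $B_n(M)$. We write $\x=\{x_1,\ldots,x_n\}$ for the set of base points.

There are two standard ways to compare the braid groups of different surfaces. The first, studied by Paris and Rolfsen~\cite{PR}, is to include one surface in another. The second is due to Gon\c{c}alves and Guaschi~\cite{GG}. If $p\colon N\to M$ is a covering of degree $d$, they proved that taking preimages of configurations defines an embedding
\[
\psi_p\colon B_n(M)\longrightarrow B_{dn}(N).
\]
They used it to transfer results on finite subgroups and on linearity from the sphere to the projective plane. One would like to know which other embeddings exist (see~\cite[Section~3.4]{GJ}). Linearity, like many other properties, depends only on a subgroup of finite index, so it is natural to allow such subgroups as domains. Our aim is to show that for a closed, orientable surface of genus at least three, coverings account for all of these embeddings.

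Let $G$ be a subgroup of $B_n(M)$, and let $S\subset N$ be the set of base points of $B_m(N)$. We say that a homomorphism $\Phi\colon G\to B_m(N)$ is \emph{induced by a covering} if there is a covering $p\colon N\to M$ such that $S$ is a $\psi_p(G)$-invariant subset of $p^{-1}(\x)$, and such that for all $\beta\in G$, the braid $\Phi(\beta)$ consists of the strings of $\psi_p(\beta)$ that start in $S$.

\begin{thm}\label{th:embed}
Let $M$ and $N$ be closed, connected, orientable surfaces of genus $g\geq 3$ and $h\geq 2$ respectively. Let $n\geq 2$ and $m\geq 1$, and let $G$ be a subgroup of finite index of $B_n(M)$. Then every injective homomorphism $G\to B_m(N)$ is induced by a covering.
\end{thm}

No bound is imposed on $m$, on $h$ or on the index of $G$.

\begin{cor}\label{cor:which}
Let $M$ and $n$ be as in Theorem~\ref{th:embed}, and let $N$ be any compact, connected surface, orientable or not, with or without boundary. Then some finite-index subgroup of $B_n(M)$ embeds in some braid group of $N$ if and only if $N$ is a finite covering space of $M$.
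\end{cor}

Both statements fail for $n=1$, since the fundamental groups of closed hyperbolic surfaces are all commensurable. We do not decide whether $B_n(M)$ is linear. Corollary~\ref{cor:which} shows that this question cannot be reduced to a surface of smaller genus by an embedding of braid groups, even after passing to finite index.

A \emph{disc twist} is the Dehn twist about a curve that bounds a disc containing at least two base points. It is a pure braid of infinite order, so Theorem~\ref{th:embed} is a special case of the following result.

\begin{thm}\label{th:main}
Let $M,N,n,m$ and $G$ be as in Theorem~\ref{th:embed}, and let $\Phi\colon G\to B_m(N)$ be a homomorphism. Then either $\Phi$ is trivial on every power of a disc twist that belongs to $G$, or $\Phi$ is induced by a covering.
\end{thm}

The closest earlier result is that of Kida and Yamagata~\cite{KY}, who showed that injections of finite-index subgroups of $P_n(M)$ into $P_n(M)$ itself are induced by homeomorphisms if $g,n\geq 2$. Chen classified the surjections between the pure braid groups of a given surface~\cite{C1}, and studied homomorphisms to hyperbolic groups from those finite-index subgroups that contain the kernel of $P_n(M)\to\pi_1(M)^n$~\cite{C2}. Chen and Salter investigated holomorphic maps between configuration spaces, and asked whether, for unordered configurations in genus at least two, they all come from coverings~\cite{CS2}. For homomorphisms between Artin braid groups, see~\cite{CKM,DHMS}.

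An arbitrary subgroup of finite index need not contain any half twist, and its cohomology is not known. We replace this missing information by complex geometry. In Section~\ref{sec:twists}, we determine the images of disc twists. We use an argument of Bridson~\cite{Br}, applied in a related setting in~\cite{CS1}, and we use the class of the diagonal as in~\cite{C1}. In Section~\ref{sec:pair}, we show that two strings that twist about each other give rise to a dominant holomorphic map from a finite cover of $F_n(M)$ to a two-point configuration space. In Section~\ref{sec:dominant}, we classify such maps by letting $M$ degenerate. The key step is to prove that a certain map of curves is unramified, by means of test curves from~\cite{GKM} and an observation of Keel~\cite{Ke}. This supplies the rank hypothesis of a theorem of Daskalopoulos and Mese~\cite{DM}, which we apply in Section~\ref{sec:proof} to conclude. The assumption $g\geq 3$ is needed in Section~\ref{sec:dominant}, and we leave the case $g=2$ open.

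\section{The images of the disc twists}\label{sec:twists}

Until the proof of Corollary~\ref{cor:which}, $M,N,n$ and $m$ are as in Theorem~\ref{th:embed}. The configuration spaces of $M$ and $N$ are aspherical manifolds, so their braid groups are torsion free. We identify $B_m(N)$ with the kernel of the homomorphism of mapping class groups $\Mod(N,S)\to\Mod(N)$, and we refer to~\cite{FaM,Iv} for Nielsen--Thurston theory. Cohomology has rational coefficients, so restriction to a subgroup of finite index is injective.

Let $\mu\in H^2(M)$ and $\nu\in H^2(N)$ be the classes of a point. Let $\pr_i$ denote the $i$th projection of a product or configuration space, and set $\mu_i=\pr_i^*\mu$. The kernel of $H^*(M^l)\to H^*(F_l(M))$ is the ideal generated by the classes of the diagonals~\cite{To}. These have the form $\Delta_{ab}=\mu_a+\mu_b-\kappa_{ab}$, where $\kappa\in H^1(M)\otimes H^1(M)$ is dual to the intersection form. It follows that in $H^*(F_l(M))$,
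\begin{equation}\label{eq:nonzero}
\mu_i\neq 0,\qquad\text{and}\qquad \mu_i\cup\pr_j^*\xi\neq 0\quad\text{if $i\neq j$ and $0\neq\xi\in H^1(M)$.}
\end{equation}
The first assertion holds because the $\kappa_{ab}$ are linearly independent. For the second, the ideal is spanned in degree three by the classes $\mu_a\cup\pr_b^*\eta+\mu_b\cup\pr_a^*\eta$, and by the classes $\Delta_{ab}\cup\pr_c^*\eta$ with $c\neq a,b$, where $\eta$ runs over a basis of $H^1(M)$. Since $g\geq 2$, the components $\kappa_{ab}\cup\pr_c^*\eta$ of the latter are linearly independent, and $\mu_i\cup\pr_j^*\xi$ is not a combination of the former.

Let $H$ be a subgroup of finite index of $P_n(M)$, and let $\Phi\colon H\to P_m(N)$ be a homomorphism. By retaining one string $s\in S$, or two distinct strings $s,t$, we obtain homomorphisms
\[
f_s\colon H\to\pi_1(N)\qquad\text{and}\qquad\Phi_{st}\colon H\to P_2(N).
\]
The class $\Delta_N\in H^2(N\times N)$ of the diagonal vanishes on $F_2(N)$, so $(f_s,f_t)^*\Delta_N=0$. If $f_s^*=f_t^*$ on $H^1(N)$, and hence on $H^*(N)$, this class equals $\chi(N)f_s^*\nu$. Thus for $s\neq t$,
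\begin{equation}\label{eq:distinct}
f_s^*\nu\neq 0\text{ in }H^2(H)\quad\Longrightarrow\quad f_s^*\neq f_t^*.
\end{equation}

Let $T\in P_n(M)$ be a disc twist whose disc contains $r$ base points. Moving this disc rigidly, along with the other $n-r$ points, defines a subgroup $U$ of $P_n(M)$. It is a central extension of $P_{n-r+1}(M)$ by $\langle T\rangle$ with Euler class $\pm\chi(M)\mu_1$. By~\eqref{eq:nonzero}, the central extension
\begin{equation}\label{eq:ext}
1\longrightarrow\langle z\rangle\longrightarrow U\cap H\longrightarrow Q\longrightarrow 1,\qquad\text{where }\langle z\rangle=\langle T\rangle\cap H,
\end{equation}
has non-zero rational Euler class. In particular, a homomorphism from a finite-index subgroup of $U\cap H$ to $\Z$ vanishes on every power of $z$ in its domain.

\begin{lem}\label{lem:twist}
With the above notation:
\begin{enumerate}[(a)]
\item some non-zero power of $\Phi(z)$ is a product, possibly empty, of powers of disc twists about disjoint curves. In particular, $f_s(z)=1$ for all $s\in S$.
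\item if $\Phi_{st}(z)\neq 1$, then $f_s$ and $f_t$ induce the same map $H^*(N)\to H^*(Q)$, and this map is non-zero on $\nu$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) A finite-index subgroup $U'$ of $U\cap H$ preserves each curve and each complementary component of the canonical reduction system of $\Phi(z)$. Suppose that a power of $\Phi(z)$ is pseudo-Anosov on some component. The centraliser of this pseudo-Anosov class is virtually infinite cyclic. So restriction to the component gives a homomorphism from a finite-index subgroup of $U'$ to $\Z$ that is non-zero on a power of $z$, which is impossible. Hence some power $\Phi(z)^k$ is a product of non-zero powers of twists about disjoint, non-isotopic curves of $N\setminus S$.

Suppose that one of these curves is essential in $N$. As $\Phi(z)^k$ is trivial in $\Mod(N)$, at least two of the curves lie in its isotopy class in $N$. List the curves of this class in order, and take $s\in S$ between the first two. Then $f_s(z^k)$ is a non-zero power of the core of the annulus between them. Its centraliser in $\pi_1(N)$ is infinite cyclic and contains $f_s(U')$, which is again impossible. So all of the curves bound discs. It follows that $f_s(z)^k=1$, and so $f_s(z)=1$.

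(b) By (a), a power of $\Phi_{st}(z)$ is a non-zero power of the twist about a disc containing $s$ and $t$. So $\Phi_{st}(U\cap H)$ lies in the stabiliser of this disc in $P_2(N)$, which is the fundamental group of the unit tangent bundle of $N$. Thus $f_s$ and $f_t$ agree on $U\cap H$ up to a change of base point. Further, $\Phi_{st}$ maps~\eqref{eq:ext} to the central extension given by the unit tangent bundle, and is injective on the kernel. So $\chi(N)f_s^*\nu$ is a non-zero multiple of the Euler class of~\eqref{eq:ext}.
\end{proof}

We say that $s$ and $t$ \emph{collide} if $\Phi_{st}$ is non-trivial on a power of some disc twist. If $\Phi$ itself is non-trivial on such a power, then two strings collide. Indeed, in Lemma~\ref{lem:twist}(a), take two strings in an outermost disc that do not lie together in a smaller one.

A subgroup of $\Mod(N,S)$ is \emph{sufficiently large} if it contains two independent pseudo-Anosov elements. Its centraliser is then finite.

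\begin{lem}\label{lem:large}
Suppose that the maps $f_s^*$, $s\in S$, are pairwise distinct, and that some $f_s(H)$ has finite index in $\pi_1(N)$. Then $\Phi(H)$ is sufficiently large.
\end{lem}

\begin{proof}
The group $\Phi(H)$ is not virtually cyclic, so by~\cite{Iv} it suffices to show that no finite-index subgroup $H'$ fixes an essential curve $c$ of $N\setminus S$. If $c$ bounds a disc in $N$, then two strings in this disc induce the same map to $H^*(H')$, and hence to $H^*(H)$. Otherwise every $f_s(H')$ lies in the fundamental group of a component of $N\setminus c$, which has infinite index.
\end{proof}

\section{The holomorphic map associated with two colliding strings}\label{sec:pair}

Let $X$ be a Riemann surface with underlying surface $M$, and let $Y\to F_n(X)$ be the finite covering corresponding to $H$. Then $Y$ is a smooth quasi-projective variety. The aim of this section is to prove the following result.

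\begin{prop}\label{prop:pair}
Suppose that $s$ and $t$ collide. Then there exist a compact Riemann surface $Z$ of genus $h$ and a dominant holomorphic map $u=(u_1,u_2)\colon Y\to F_2(Z)$ such that $u_1^*H^1(Z)=f_s^*H^1(N)$ and $u_2^*H^1(Z)=f_t^*H^1(N)$.
\end{prop}

\subsection{Compactifications}\label{sec:compact}

Let $X[n]$ be the Fulton--MacPherson compactification of $F_n(X)$~\cite{FuM}. It parametrises the stable $n$-pointed curves obtained by attaching rational trees to $X$. Its boundary has simple normal crossings, with a component $D_I$ for each subset $I$ of $[n]=\{1,\ldots,n\}$ with $|I|\geq 2$. Along $D_I$, the points indexed by $I$ lie on a rational tail, and we say that they form a \emph{cluster}. A meridian of $D_I$ is a disc twist.

Let $\overline Y\to X[n]$ be the normalisation of $X[n]$ in $Y$. Locally, this finite map is a quotient of a covering obtained by extracting roots of the boundary coordinates. In particular, distinct components of the preimage of a given $D_I$ are disjoint. By the extension theorem for maps to compact hyperbolic spaces~\cite{Ko}, a holomorphic map from $Y$ to a compact Riemann surface of genus at least two extends to $\overline Y$.

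Let $\widehat Y\to\overline Y$ be a projective resolution such that $\widehat Y\setminus Y$ has simple normal crossings. The local fundamental group of $Y$ at a point of $\widehat Y$ maps into a subgroup of $P_n(M)$ generated by commuting disc twists. By Lemma~\ref{lem:twist}(a):
\begin{equation}\label{eq:local}
\parbox{0.84\textwidth}{the image under $\Phi$ of each local fundamental group has a finite-index subgroup that consists of multitwists about a fixed family of disjoint curves, each of which bounds a disc in $N$.}
\end{equation}
Therefore each $f_s$ factors through $\pi_1(\widehat Y)$. We write $\equiv$ for numerical equivalence of $\Q$-divisors.

\begin{lem}\label{lem:pencil}
Let $v\colon Y\to C$ be a non-constant holomorphic map to a compact Riemann surface of genus at least two. Then $v^*[\mathrm{pt}]\neq 0$ in $H^2(Y)$.
\end{lem}

\begin{proof}
Suppose not. Push the nef class $v^*[\mathrm{pt}]$ forward from $\overline Y$ to $X[n]$, and sum over the symmetric group. The resulting class $\theta$ is nef and vanishes on $F_n(X)$, so $\theta=\sum_I c_{|I|}D_I$. Set $c_1=0$. The degree of $\theta$ on a curve along which a single point moves is $(n-1)c_2$. This is positive, since $v$ depends on at least one coordinate.

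Moving a cluster of all $n$ points, of fixed shape, along $X$ gives $(2-2g)c_n\geq 0$, so $c_n\leq 0$. For $1\leq r<n$, moving a cluster of $r$ points along $X$ while the other points form a fixed cluster gives
\begin{equation}\label{eq:test}
c_n-(2g-1)c_r-c_{n-r}\geq 0,
\end{equation}
where a cluster of one point is just a point. Taking $r=1$, we have $c_{n-1}\leq c_n\leq 0$, which is a contradiction if $n\leq 3$.

If $n\geq 4$, fix a rational curve with two components that carry $2$ and $n-2$ of the points respectively. Attach it to a fixed point of $X$ at a variable point of the second component. This family gives
\[
(n-2)c_{n-1}-(n-3)c_n+c_{n-2}-c_2\geq 0,
\]
so $c_{n-2}\geq c_2$. Then~\eqref{eq:test} with $r=2$ yields $2gc_2\leq c_n\leq 0$, a contradiction.
\end{proof}

\subsection{The construction of the map}

We use the Siu--Beauville theorem in the following form (see~\cite{Ca,Py}). A homomorphism from the fundamental group of a compact K\"ahler manifold onto that of a closed, orientable surface of genus at least two factors through the homomorphism induced by a holomorphic map, with connected fibres, onto a compact Riemann surface of genus at least two.

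\begin{proof}[Proof of Proposition~\ref{prop:pair}]
Let $Q$ be the group~\eqref{eq:ext} of a twist for which $s$ and $t$ collide. By Lemma~\ref{lem:twist}(b), the images of $f_s$ and $f_t$ are not free, so they have finite index. Hence $f_s$ is induced by a composition
\[
\widehat Y\xrightarrow{\ v_s\ }C_s\xrightarrow{\ \varphi_s\ }N,
\]
where $v_s$ is holomorphic with connected fibres and $\varphi_s$ is continuous, and similarly for $t$. By the same lemma, the degrees $a$ of $\varphi_s$ and $b$ of $\varphi_t$ are non-zero. Lemma~\ref{lem:pencil} and~\eqref{eq:distinct} then give $f_s^*\neq f_t^*$.

We claim that $v=(v_s,v_t)\colon\widehat Y\to C_s\times C_t$ is surjective. If not, we may identify $v_s$ with $v_t$. The map $H^*(C_s)\to H^*(Q)$ is non-zero in degree two, so it is injective by Poincar\'e duality. Lemma~\ref{lem:twist}(b) then implies that $\varphi_s^*=\varphi_t^*$, contradicting $f_s^*\neq f_t^*$.

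Let $\Gamma=(\varphi_s\times\varphi_t)^*\Delta_N$, and let $\mathcal D$ be the set of boundary components of $\widehat Y$ whose meridians have non-trivial image under $\Phi_{st}$. The homomorphism $\Phi_{st}$ factors through the fundamental group of the complement of these components, so $v^*\Gamma$ vanishes on that complement. Hence
\begin{equation}\label{eq:support}
v^*\Gamma=\sum_{D\in\mathcal D}k_D\,[D],\qquad k_D\in\Q.
\end{equation}
The meridian of $D\in\mathcal D$ is central in the fundamental group of the normal circle bundle over a dense open subset of $D$. By~\eqref{eq:local}, the image of this group in $P_2(N)$ preserves a disc containing $s$ and $t$. So $f_s$ and $f_t$ induce the same map $H^1(N)\to H^1(D)$.

Restrict~\eqref{eq:support} to a general complete intersection surface in $\widehat Y$ (or to $\widehat Y$ itself if $n=2$), and push forward by $v$. We see that $\Gamma$ is a rational combination of the classes of irreducible curves $E_j\subset C_s\times C_t$, on each of which $\varphi_s$ and $\varphi_t$ induce the same map from $H^1(N)$.

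In particular, the component of $\Gamma$ in $H^1(C_s)\otimes H^1(C_t)$ is a Hodge class. The associated morphism of Hodge structures $H^1(C_t)\to H^1(C_s)$ has image $\varphi_s^*H^1(N)$, and sends $\varphi_t^*\xi$ to $b\,\varphi_s^*\xi$. The same holds with $s$ and $t$ exchanged. So $H^1(N)$ has a Hodge structure for which both $\varphi_s^*$ and $\varphi_t^*$ are morphisms. This makes $A=H_1(N;\mathbb R)/H_1(N;\Z)$ into a complex torus of dimension $h$, and there are holomorphic maps $\alpha_s\colon C_s\to A$ and $\alpha_t\colon C_t\to A$ that induce $\varphi_{s*}$ and $\varphi_{t*}$ on $H_1$.

The difference $\alpha_s-\alpha_t$ takes a constant value $e_j$ on $E_j$. After a translation, $\alpha_s$ and $\alpha_t$ therefore have the same image $K$, and each $e_j$ belongs to the group $\Lambda$ of translations that preserve $K$. The curve $K$ generates $A$ and $h\geq 2$, so $\Lambda$ is finite. Let $Z$ be the normalisation of $K/\Lambda$, and let $\varphi'_s\colon C_s\to Z$ and $\varphi'_t\colon C_t\to Z$ be the induced holomorphic maps.

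The map $\varphi'_s\times\varphi'_t$ sends each $E_j$ onto the diagonal $\Delta_Z$, so it pushes $\Gamma$ forward to a multiple of $\Delta_Z$. This multiple is non-zero because $a\neq 0$. The mixed K\"unneth component of $\Gamma$ has rank $2h$, so the genus of $Z$ is at most $h$. Since $Z$ generates $A/\Lambda$, its genus is exactly $h$, and there is an isomorphism $\iota\colon H^1(Z)\to H^1(N)$ such that $\varphi_s'^*=\varphi_s^*\iota$ and $\varphi_t'^*=\varphi_t^*\iota$. These equalities show that $\iota$ multiplies the intersection form by $c=\deg(\varphi'_s)/a=\deg(\varphi'_t)/b$. Hence $(\varphi'_s\times\varphi'_t)^*\Delta_Z=c\,\Gamma$.

Set $u=(\varphi'_s\times\varphi'_t)\circ v\colon\widehat Y\to Z\times Z$. This map is surjective, and $u^*\Delta_Z\equiv c\sum k_DD$. Every component of either side is contracted to a point by $(\alpha_s-\alpha_t)\circ v$, a map whose image has dimension two. Such divisors are numerically independent: their traces on a general complete intersection surface are contracted by a generically finite map, and so have negative definite intersection matrix. Thus the two divisors are equal. In particular, $u^{-1}(\Delta_Z)$ is disjoint from $Y$, as required.
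\end{proof}

\section{The classification of the dominant maps to $F_2(Z)$}\label{sec:dominant}

We call $X$ \emph{generic} if its point in the moduli space $\M_g$ lies on no proper subvariety defined over $\overline{\Q}$. In this section, we prove:

\begin{prop}\label{prop:dominant}
Let $X$ be generic of genus $g\geq 3$, let $Y$ be a connected finite covering of $F_n(X)$, and let $Z$ be a compact Riemann surface of genus $h\geq 2$. If $u=(u_1,u_2)\colon Y\to F_2(Z)$ is holomorphic and dominant, then there exist an unramified holomorphic covering $p\colon Z\to X$ and indices $i\neq j$ such that $p\circ u_1=\pr_i$ and $p\circ u_2=\pr_j$.
\end{prop}

\subsection{The extension of the map over moduli space}

Let $\T_{g,n}$ denote Teichm\"uller space, and let $\Mod_{g,n}$ denote the pure mapping class group. The varieties $X,Y,Z$ and the map $u$ are defined over a finitely-generated $\overline{\Q}$-subalgebra of $\C$. As $X$ is generic, they form a fibre of a family of such data over a smooth, connected variety $B$ that has a smooth, dominant morphism to $\M_g$. Let $\mathcal Y_B$ be the total space of the family of the varieties $Y$. It maps to both $\M_{g,n}$ and $\M_{h,2}$.

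The image $\Pi$ of $\pi_1(\mathcal Y_B)$ in $\Mod_{g,n}$ has finite index. The kernel meets the normal subgroup $\pi_1(Y)$ trivially, and so commutes with it. Since $u$ is dominant, $u_*\pi_1(Y)$ has finite index in $P_2(Z)$, and thus has trivial centraliser in $\Mod_{h,2}$. So the monodromy $\pi_1(\mathcal Y_B)\to\Mod_{h,2}$ factors through $\Pi$.

By the rigidity theorem of Imayoshi and Shiga~\cite{IS}, a non-constant holomorphic family of pointed Riemann surfaces over an algebraic curve is determined by its monodromy. Applying this to curves in the fibres of $\mathcal Y_B\to B$, we see that two marked members of our family over the same point of $\T_g$ define the same map to $\T_{h,2}$. We thus obtain a $\Pi$-equivariant holomorphic map to $\T_{h,2}$, defined outside a proper analytic subset of $\T_{g,n}$. Since $\T_{h,2}$ is a bounded domain that is complete for the Carath\'eodory metric~\cite{Ea}, this map extends to
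\[
\widetilde u\colon\T_{g,n}\longrightarrow\T_{h,2},
\]
and it covers a map $\T_g\to\T_h$. The induced map $\T_{g,n}/\Pi\to\M_{h,2}$ is rational and holomorphic, so it is a morphism.

Replace $\Pi$ by a finite-index subgroup that acts trivially on the homology modulo $3$ of both closed surfaces, and replace $Y$ by the corresponding fibre of $\mathcal Y=\T_{g,n}/\Pi$. This does not affect the conclusion of the proposition. Let $\overline{\mathcal Y}$ be the normalisation in $\mathcal Y$ of the Deligne--Mumford compactification $\Mb_{g,n}$. It is a toroidal compactification of $\mathcal Y$. By Mochizuki's extension theorem~\cite{Mo}, a family of smooth pointed curves over the interior of a toroidal variety extends to a family of stable pointed curves, provided that it does so at the generic points of the boundary. The level structure ensures this condition. So we have a morphism
\[
\overline u\colon\overline{\mathcal Y}\longrightarrow\Mb_{h,2}.
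\]

\subsection{The restriction to the small diagonal}

Let $\delta\cong\Mb_{h,1}$ be the divisor of $\Mb_{h,2}$ along which the two points form a cluster. Then $\overline u^*\delta$ is an effective divisor supported on the boundary of $\overline{\mathcal Y}$. On the fibre $\overline Y$, it restricts to $u^*\Delta_Z$, which is non-zero because $u$ is dominant.

On the square of a curve of genus $\gamma\geq 2$, we write $K_1,K_2$ for the pull-backs of the canonical class, and $\Delta$ for the diagonal. The classes $K_i+\Delta$ are nef, have square $2\gamma-2$, and have degree zero on $\Delta$.

\begin{lem}\label{lem:small}
Some component of $u^*\Delta_Z$ lies over $D_{[n]}$.
\end{lem}

\begin{proof}
Suppose not. Take a component $D$ over $D_I$, and let $J=[n]\setminus I$. The configurations in which $I$ and $J$ form clusters of fixed general shapes sweep out a surface $X\times X$ in $X[n]$. This surface lies in $D_I$, and in $D_J$ if $|J|\geq 2$. These divisors restrict to it as $-(K_1+\Delta)$ and $-(K_2+\Delta)$ respectively. The only other boundary component that it meets is $D_{[n]}$.

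On a component of the preimage of this surface in $D$, we have $u_1=u_2$, so $u^*\Delta_Z$ restricts to $-u_1^*K_Z$. Hence $u_1^*K_Z$ is numerically the pull-back of $k(K_1+\Delta)+k'(K_2+\Delta)$, where $k>0$ and $k'\geq 0$. The former class has square zero and the latter has positive square, a contradiction.
\end{proof}

So $\overline u^*\delta$ has a component over the divisor $\Mb_{g,1}\times\Mb_{0,n+1}$ of $\Mb_{g,n}$. Fix a general point $*$ of $\M_{0,n+1}$. Inside this component, choose an irreducible component of the preimage of $\Mb_{g,1}\times\{*\}$, and let $\mathcal C$ be its normalisation. Then $\mathcal C$ is finite over $\Mb_{g,1}$, and $\overline u$ maps it to $\delta\cong\Mb_{h,1}$. Let $L_g$ and $L_h$ be the pull-backs to $\mathcal C$ of the cotangent line bundles at the marked points of $\Mb_{g,1}$ and $\Mb_{h,1}$.

\begin{lem}\label{lem:proportional}
There is a rational number $k>0$ such that $L_h\equiv kL_g$.
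\end{lem}

\begin{proof}
The normal bundles of $\delta$ and of $\Mb_{g,1}\times\Mb_{0,n+1}$ restrict to $\mathcal C$ as the duals of $L_h$ and $L_g$ respectively. The components of the preimage of the latter divisor in $\overline{\mathcal Y}$ are disjoint. Restricting $\overline u^*\delta$ to $\mathcal C$, we obtain
\[
L_h\equiv kL_g-E,
\]
where $k>0$, and $E$ is an effective $\Q$-divisor lying over the boundary of $\Mb_{g,1}$. The cotangent line bundle on $\Mb_{h,1}$ is nef, and finite push-forward preserves nefness. So on $\Mb_{g,1}$, a class of the form
\[
k\psi-b_0\delta_0-\sum_{r=1}^{g-1}b_r\delta_r,\qquad b_0,\ldots,b_{g-1}\geq 0,
\]
is nef, and $E=0$ if all of the $b_r$ vanish. Here $\psi$ is the cotangent class, $\delta_0$ is the class of the irreducible nodal curves, and $\delta_r$ is that of the curves with an unmarked tail of genus $r$.

We use two kinds of test curve from~\cite[Section~2]{GKM}, on which $\psi$ has degree zero. A pencil of plane cubics attached as an unmarked tail has $\delta_0=12$ and $\delta_1=-1$, so $b_1\geq 12b_0$. Next, take a varying four-pointed rational curve. Attach two of its points to a fixed curve of genus $r-1$, or to each other if $r=1$. Attach the other two to a fixed curve of genus $g-r-1$ that carries the marked point. This family has $\delta_0=-2$ and $\delta_r=1$, so $b_r\leq 2b_0$. Thus $12b_0\leq 2b_0$, and all of the coefficients vanish.
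\end{proof}

\subsection{The absence of ramification}

The following observation is essentially Keel's~\cite[Section~3]{Ke}.

\begin{lem}\label{lem:keel}
Let $X_0$ be a compact Riemann surface of genus at least two. Let $R$ be a divisor on $X_0\times X_0$ whose support is disjoint from $\Delta$. If $R\equiv r(K_1+\Delta)$, then $r=0$.
\end{lem}

\begin{proof}
Intersecting with a fibre of the first projection shows that $r\in\Z$. Let $R'$ be the image of $R$ under the exchange of the factors. A numerically trivial line bundle on $X_0\times X_0$ is an exterior product of line bundles of degree zero. So $\mathcal O(R-R')\cong\pr_1^*L\otimes\pr_2^*L^{-1}$, where $\deg L=-r\chi(X_0)$. This bundle is trivial near $\Delta$. The resulting isomorphism $\pr_1^*L\cong\pr_2^*L$ is a non-zero constant along $\Delta$, so it defines a holomorphic connection on $L$. Hence $\deg L=0$.
\end{proof}

\begin{lem}\label{lem:one}
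In Lemma~\ref{lem:proportional}, $k=1$.
\end{lem}

\begin{proof}
Let $\mathcal C\to\mathcal B\to\Mb_g$ be the Stein factorisation. The fibres of $\mathcal C\to\mathcal B$ are connected curves. The map to $\Mb_h$ is constant on the general fibre, and hence on every fibre. Because of the level structures, there are therefore families of stable curves $\mathcal X\to\mathcal B$ and $\mathcal Z\to\mathcal B$, of genus $g$ and $h$, and morphisms
\[
q\colon\mathcal C\to\mathcal X\quad\text{and}\quad f\colon\mathcal C\to\mathcal Z
\]
over $\mathcal B$, such that $L_g=q^*\omega_{\mathcal X/\mathcal B}$ and $L_h=f^*\omega_{\mathcal Z/\mathcal B}$. The map $q$ is finite, and on reduced fibres it is unramified away from the nodes. By Lemma~\ref{lem:proportional}, $f$ contracts no component of any fibre, so it is finite too.

The derivative of $f$ along the fibres is a section $\sigma$ of $L_g\otimes L_h^{-1}$. It is regular outside the preimages under $q$ and $f$ of the nodes. These have codimension two and $\mathcal C$ is normal, so $\sigma$ is regular everywhere.

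Fix a smooth curve $X_0$ of genus $g-1\geq 2$. Consider the complete family of stable curves obtained by attaching a fixed elliptic tail at a variable point of $X_0$. The components of genus $g-1$ form the surface $X_0\times X_0$, the second coordinate being the point of attachment. The relative dualising sheaf restricts to it as $K_1+\Delta$. Lift this family to a map $B_0\to\mathcal B$ from a smooth complete curve. Let $\Sigma$ be the normalisation of an irreducible component of $\mathcal C\times_{\mathcal B}B_0$ that lies over $X_0\times X_0$. Let $\Delta_1,\ldots,\Delta_l$ be the components of the preimage of $\Delta$ in $\Sigma$. On $\Sigma$, we have
\begin{equation}\label{eq:numbers}
L_g^2>0\qquad\text{and}\qquad L_g\cdot\Delta_j=0\quad\text{for all $j$.}
\end{equation}
The map $f$ induces a finite map from $\Sigma$ onto the normalisation $W$ of a component of $\mathcal Z\times_{\mathcal B}B_0$. After a finite base change, we may assume that $W\to B_0$ is a family of nodal curves with smooth connected general fibre, that the $\Delta_j$ are sections, and that the nodes of the general fibre of $\mathcal Z\times_{\mathcal B}B_0$ give a union $P\subset W$ of sections. Then $L_h=f^*\Omega$ on $\Sigma$, where $\Omega=\omega_{W/B_0}(P)$.

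We claim that $f(\Delta_j)\subset P$ for all $j$. By~\eqref{eq:numbers} and Lemma~\ref{lem:proportional}, $\Omega^2>0$ and $\Omega\cdot f(\Delta_j)=0$. Pass to the minimal resolution of $W$, on which $\Omega$ is given by the same formula, and let $\tau$ be the section corresponding to $f(\Delta_j)$. The Hodge index theorem gives $\tau^2<0$. If $\tau\not\subset P$, then adjunction gives $\Omega\cdot\tau=-\tau^2+P\cdot\tau>0$, a contradiction. This proves the claim.

So on a general fibre of $\Sigma$, at its point of intersection with $\Delta_j$, both $L_g$ and $L_h$ are generated by logarithmic differentials. A map $w\mapsto w^e$ pulls $dw/w$ back to $e\,dw/w$, so $\sigma$ does not vanish identically on $\Delta_j$. As $L_g\otimes L_h^{-1}$ has degree zero on $\Delta_j$, the section $\sigma$ vanishes nowhere on $\Delta_j$. The divisor of $\sigma$ on $\Sigma$ is thus disjoint from all of the $\Delta_j$, and it is numerically equivalent to $(1-k)L_g$. Applying Lemma~\ref{lem:keel} to its push-forward to $X_0\times X_0$, we obtain $k=1$.
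\end{proof}

To finish, we use a theorem of Earle and Kra~\cite{EK}: if $g\geq 3$, the only holomorphic sections of the universal family of closed Riemann surfaces over $\T_{g,n}$ are the $n$ marked points.

\begin{proof}[Proof of Proposition~\ref{prop:dominant}]
For $y\in\T_g$, let $X_y$ be the corresponding Riemann surface, and let $Z_y$ be the surface given by the image of $y$ in $\T_h$. By Lemma~\ref{lem:one} and the Riemann--Hurwitz formula, $f$ is unramified on the fibres of $\mathcal C$ over $\M_g$. So these fibres are unramified coverings of both $X_y$ and $Z_y$. Since $\T_g$ is contractible, this identifies the universal covers of $X_y$ and $Z_y$, holomorphically in $y$. Let $\mathcal F\to\T_g$ be the family of these universal covers. Both $\pi_1(X)$ and $\pi_1(Z)$ act on it.

The first marked point of $\widetilde u$ lifts to a holomorphic map $w\colon\T_{g,n}\to\mathcal F$ over $\T_g$. For each $\gamma\in\pi_1(Z)$, the projection of $\gamma w$ to $\mathcal F/\pi_1(X)$ is a holomorphic section of the universal family over $\T_{g,n}$. Hence $\gamma w$ is a lift of one of the marked points. Let $w$ be a lift of the $i$th point. Then $\gamma w$ does not change when the other points move, so it is also a lift of the $i$th point. As $w$ has open image, $\gamma$ acts on $\mathcal F$ as an element of $\pi_1(X)$.

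Thus $\pi_1(Z)\subset\pi_1(X)$, and the resulting covering $p\colon Z\to X$ satisfies $p\circ u_1=\pr_i$. The theorem of Earle and Kra applied to the second marked point gives $p\circ u_2=\pr_j$ for some $j$. Finally, $i\neq j$ because $u$ is dominant.
\end{proof}

\section{The classification of the embeddings}\label{sec:proof}

In this section, we prove Theorem~\ref{th:main} and Corollary~\ref{cor:which}. Let $\overline{\T}_{h,m}$ be the completion of $\T_{h,m}$ for the Weil--Petersson metric. It is a complete CAT(0) space. We use the following result of Daskalopoulos and Mese, the existence part of which rests on~\cite{DW}.

\begin{thm}[\cite{DM}]\label{th:dm}
Let $Y$ be a complete K\"ahler manifold of finite volume, with finitely-generated fundamental group and universal cover $\widetilde Y$. Let $\pi_1(Y)\to\Mod_{h,m}$ be a homomorphism with sufficiently large image that admits an equivariant map $\widetilde Y\to\overline{\T}_{h,m}$ of finite energy. Then there is an equivariant pluriharmonic map $\widetilde Y\to\T_{h,m}$. If its real rank is at least three at some point, then it is holomorphic or anti-holomorphic.
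\end{thm}

We return to the notation of Sections~\ref{sec:twists} and~\ref{sec:pair}.

\begin{lem}\label{lem:holo}
Suppose that $\Phi\colon H\to P_m(N)$ has sufficiently large image, and that $\Phi^*$ is non-zero on $H^3(P_m(N))$. Then $\Phi$ is induced by a holomorphic map $Y\to F_m(Z)$, where $Z$ is a Riemann surface with underlying surface $N$.
\end{lem}

\begin{proof}
Equip $Y$ with a K\"ahler metric of Poincar\'e type along $\widehat Y\setminus Y$. It is complete, has finite volume, and dominates a smooth metric on $\widehat Y$. Cover $\widehat Y$ by finitely many coordinate polydiscs $V_a$ adapted to the boundary, and take a smooth partition of unity subordinate to this covering.

By~\eqref{eq:local}, the stabiliser of a component of the preimage of $V_a\cap Y$ in $\widetilde Y$ has a finite-index subgroup that fixes a point of $\overline{\T}_{h,m}$, namely any point at which the curves of~\eqref{eq:local} are pinched. The stabiliser thus has a finite orbit, and hence a fixed point. Assign such fixed points equivariantly to these components. Send each point of $\widetilde Y$ to the barycentre of the points assigned to the components that contain it, weighted by the partition of unity. Up to the action of $H$, only finitely many pairs of components overlap over the supports of the partition. So the distances between the points being averaged are uniformly bounded. The map is therefore Lipschitz, and has finite energy.

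The pluriharmonic map of Theorem~\ref{th:dm} descends to a smooth map from $Y$ to the aspherical manifold $\T_{h,m}/P_m(N)$ that induces $\Phi$. It is non-zero on $H^3$, so its rank is at least three somewhere. After reversing the orientation of $N$ if necessary, it is holomorphic. Its composition with the projection to the bounded domain $\T_h$ is constant, since $Y$ is quasi-projective. So it takes values in a fibre $F_m(Z)$ of this projection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Suppose that $\Phi$ is non-trivial on a power of a disc twist. Choose a normal subgroup $H$ of finite index of $B_n(M)$ that lies in $G\cap P_n(M)$ and whose image under $\Phi$ is pure. As $B_m(N)$ is torsion free, two strings $s,t$ of $\Phi|_H$ collide. Take $X$ to be generic. By Propositions~\ref{prop:pair} and~\ref{prop:dominant}, there exist $i\neq j$ such that
\begin{equation}\label{eq:contains}
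\pr_i^*H^1(M)\subset f_s^*H^1(N)\qquad\text{and}\qquad\pr_j^*H^1(M)\subset f_t^*H^1(N).
\end{equation}
We also saw in the proof of Proposition~\ref{prop:pair} that $f_s^*\neq f_t^*$, and that $f_s(H)$ has finite index.

Choose a subset $S'\subset S$, containing $s$ and $t$, that has exactly one element for each of the distinct maps $f_r^*$, $r\in S$. Let $\Phi'$ be obtained from $\Phi|_H$ by erasing the other strings. Its image is sufficiently large by Lemma~\ref{lem:large}. By~\eqref{eq:contains}, the image of $\Phi'^*$ contains the classes $\mu_i\cup\pr_j^*\xi$, which are non-zero for $\xi\neq 0$ by~\eqref{eq:nonzero}. So by Lemma~\ref{lem:holo}, $\Phi'$ is induced by a holomorphic map $(u_r)_{r\in S'}\colon Y\to F_{|S'|}(Z)$.

The map $(u_s,u_t)$ is dominant. To see this, take a non-zero holomorphic $1$-form $\eta$ on $X$. By~\eqref{eq:contains} and Hodge theory on $\widehat Y$, the forms $\pr_i^*\eta$ and $\pr_j^*\eta$ are pull-backs of holomorphic forms by $u_s$ and $u_t$ respectively, and their exterior product is non-zero. Proposition~\ref{prop:dominant} then gives a covering $p\colon Z\to X$ for which $p\circ u_s$ and $p\circ u_t$ are coordinate projections, necessarily $\pr_i$ and $\pr_j$.

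Let $r\in S'\setminus\{s,t\}$. The map $u_r$ is not constant, since it never agrees with $u_s$, which is onto. So one of $(u_r,u_s)$ and $(u_r,u_t)$ is dominant, say the first. Proposition~\ref{prop:dominant} gives a covering $p'$ for which $p'\circ u_r$ and $p'\circ u_s$ are coordinate projections. Locally, $u_s$ depends only on the $i$th coordinate. So $p'\circ u_s=\pr_i=p\circ u_s$, and $p'=p$. Thus every $u_r$ is a lift along $p$ of a coordinate projection. Identifying $Z$ with $N$ by means of the marking at the base point of $Y$, we conclude that $\Phi'$ is induced by the covering $p$.

In particular, for each $r\in S'$, the class $f_r^*\nu$ is a non-zero multiple of one of $\mu_1,\ldots,\mu_n$. By~\eqref{eq:nonzero} and~\eqref{eq:distinct}, no other string of $S$ induces the same map in cohomology. Hence $S'=S$.

It remains to pass from $H$ to $G$. Shrinking $H$, we may assume that $\psi_p(H)$ is pure. The argument of the previous paragraph shows that distinct strings of $\psi_p|_H$ induce distinct maps $H^1(N)\to H^1(H)$. Let $\beta\in G$ and $r\in S$. The images of $r$ under the permutations of $\Phi(\beta)$ and of $\psi_p(\beta)$ both induce the map obtained from $f_r^*$ by conjugation by $\beta$, so they coincide. Thus $S$ is $\psi_p(G)$-invariant. Let $\psi\colon G\to B_m(N)$ be obtained from $\psi_p$ by erasing the strings outside $S$. Since $\psi$ and $\Phi$ agree on the normal subgroup $H$, the braid $\psi(\beta)^{-1}\Phi(\beta)$ centralises the sufficiently large group $\Phi(H)$. It therefore has finite order, and so is trivial. Hence $\Phi=\psi$.
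\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:which}]
If $N$ covers $M$, the required embedding is that of~\cite[Theorem~1]{GG}. Conversely, let $\Phi\colon H\to P_m(N)$ be injective, where $H$ has finite index in $P_n(M)$. If $N$ is closed and orientable of genus at least two, we apply Theorem~\ref{th:embed}. We show that no other case occurs.

Suppose that $N$ is orientable with non-empty boundary. Attach a surface of genus two to each boundary component to obtain a closed surface $N'$. Then $P_m(N)$ embeds in $P_m(N')$~\cite{PR}. For any homomorphism $H\to P_m(N)$, the images of the strings have infinite index in $\pi_1(N')$. By Theorem~\ref{th:main}, every such homomorphism is therefore trivial on the powers of disc twists, and so is not injective.

If $N$ is the sphere or the torus, then $P_m(N)$ is either finite or the direct product of a finitely-generated Abelian group and a pure braid group of an orientable surface with boundary (see~\cite[Section~5]{GG}). A power of a disc twist dies in the first factor by the remark following~\eqref{eq:ext}, and in the second by the previous paragraph. So $\Phi$ is not injective.

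Finally, suppose that $N$ is non-orientable. Compose $\Phi$ with the embedding of~\cite{GG} given by the orientable double covering $\widetilde N\to N$. By the previous cases, $\widetilde N$ is closed of genus at least two, and the composition is induced by a covering $\widetilde N\to M$. Orient $\widetilde N$ by this covering. On a subgroup of finite index, each string then pulls back the class of a point to a positive multiple of some $\mu_i$. But two strings that are exchanged by the deck transformation of $\widetilde N\to N$ pull it back to opposite classes. This is impossible, because the $\mu_i$ are linearly independent, by the description of the kernel of $H^2(M^n)\to H^2(F_n(M))$ in Section~\ref{sec:twists}.
\end{proof}

\end{document}
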